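\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\D}{{\mathbb D}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{conjM}{Milnor's Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Milnor's conjecture and the rank of the regulator]{Milnor's
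Conjecture and the Rank of the Regulator on Cyclotomic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper concerns Milnor's conjecture on the volumes of ideal
hyperbolic tetrahedra with rational dihedral angles. For almost every
denominator we obtain a number of rationally independent volumes close
to the square root of the number that Milnor predicts. We also prove
the conjectured independence for almost every choice of a fixed number
of these volumes. Both results translate into statements about the
regulator on the Bloch group of a cyclotomic field.

We write $e(x)=e^{2\pi\sqrt{-1}\,x}$ and $\zeta_N=e(1/N)$. By {\em
almost all} $N$ we mean all positive integers outside a set of density
zero. On the unit circle the Bloch-Wigner dilogarithm is
$$D_2(e(x))=\sum_{m\ge1}\frac{\sin 2\pi mx}{m^2}.$$
For $0<x<\frac12$ this is the volume of the ideal tetrahedron with
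dihedral angles $2\pi x$, $\frac\pi2-\pi x$, $\frac\pi2-\pi x$. For
$N\ge3$ let $\rk(N)$ be the dimension of the $\Q$-vector space spanned by
the $\varphi(N)/2$ numbers
$$D_2(\zeta_N^a),\qquad 0<a<N/2,\quad \gcd(a,N)=1.$$

\begin{conjM}[\cite{milnor1}]
$\rk(N)=\varphi(N)/2$ for every $N\ge3$.
\end{conjM}

As Neumann and Yang explain in \cite[sect.~4]{neumann-yang}, this is
the cyclotomic case of Ramakrishnan's conjecture \cite{ramakrishnan}
that the regulator is injective on Bloch groups modulo torsion. We know
of no published proof that $\rk(N)\ge2$ for even one $N$. Our main
result is the following.

\begin{thmA}
For almost all $N$,
$$\rk(N)\ge\frac{\sqrt N}{(\log N)^3}.$$
More precisely, for $X\ge3$ and $d\ge1$ the number of $N\le X$ with
$\rk(N)\le d$ is $O\bigl(X^{1/3}d^{4/3}(\log X)^3\bigr)$, with an
absolute implied constant.
\end{thmA}

If only a fixed number of the volumes are taken, the expected
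independence almost always holds, even over the cyclotomic field.

\begin{thmB}
Fix $r\ge1$ and $\epsilon>0$. There is a $c>0$ such that the following
holds for all but $O(X^\epsilon)$ of the integers $N\le X$. The numbers
$$1,\ \pi^2,\ D_2(\zeta_N^{a_1}),\ \dots,\ D_2(\zeta_N^{a_r})$$
are linearly independent over $\Q(\zeta_N)$ for all but a proportion
$rN^{-c}$ of the $r$-tuples $(a_1,\dots,a_r)$ of units modulo $N$.
\end{thmB}

In particular, almost all of these tetrahedra have irrational volume.
Milnor later extended his conjecture to the higher polylogarithms
\cite{milnor2}, and we prove both theorems in every weight (Theorems
\ref{rank} and \ref{generic}). We do not prove the conjecture itself,
and the method does not decide it for any given $N$.

The closest earlier result is due to Lai and Li \cite{lai-li}. For fixed
$s\ge2$ they show that the Hurwitz values
$\zeta(s,a/N)-(-1)^s\zeta(s,1-a/N)$ span a $\Q$-space of dimension at
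least $(1/\log2-o(1))\log N$. For $s=2$ these are related to Milnor's
numbers by a matrix with cyclotomic entries. That matrix does not
preserve rational dimension, and their bound is compatible with
$\rk(N)=1$ for all $N$. As for single values, Calegari, Dimitrov and Tang
\cite{cdt} proved that $1$, $\pi^2$ and $D_2(\zeta_3)/\sqrt3$ are
linearly independent over $\Q$, and the irrationality of Catalan's
constant $D_2(\zeta_4)$ is announced in \cite{openai} and \cite{sun}.
These results do not compare two volumes with each other.

The main obstacle is that $\zeta_N$ has degree $\varphi(N)$, while an
analytic estimate is available at only one embedding. We therefore treat
all bad denominators $N$ of size $X$ at once. Their roots of unity
have degree at most about $X$, but there are many more than $X$ of them.
Two further observations are needed. First, a classical modification of
the polylogarithm removes the transcendental numbers $\log|1-\zeta|$
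from its Taylor coefficients, at a bounded cost. Second, the conditions
that eliminate the unknown volumes are preserved by substitutions
$y\mapsto y^t$, so many auxiliary functions can share them. This is what
produces the exponent $\frac12$.

The other tools are standard. We use interpolation determinants in the
manner of Laurent \cite{laurent}, and a form of Shidlovsky's lemma with
several points and several solutions, as in Bertrand and Beukers
\cite{bertrand-beukers} and Fischler \cite{fischler1}. Fischler
\cite{fischler2} showed, for odd zeta values, that non-explicit
approximations can give power bounds where explicit ones give logarithms.
The use of algebraic points of varying degree goes back to work of
Bertrand and Chudnovsky on the Schneider-Lang theorem.

\section{Polylogarithms at roots of unity}

Fix an integer $s\ge2$. All implied constants may depend on $s$. Put
$$C_s(x)=\sum_{m\ge1}\frac{\sin2\pi mx}{m^s}\quad(s\text{ even}),\qquad
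C_s(x)=\sum_{m\ge1}\frac{\cos2\pi mx}{m^s}\quad(s\text{ odd}).$$
Thus $C_2(x)=D_2(e(x))$ and $C_s(-x)=\pm C_s(x)$. The next lemma is well
known (cf.~\cite{milnor2}).

\begin{lemma}\label{primitive}
The $\Q$-span $V_N$ of the $C_s(a/N)$ with $\gcd(a,N)=1$ contains
$C_s(a/N)$ for every integer $a$.
\end{lemma}

\begin{proof}
It suffices to show $V_{N/p}\subset V_N$ for each prime $p\mid N$. Let
$x\in\Q/\Z$ have order $N/p$. We have
$\sum_{px'=x}C_s(x')=p^{1-s}C_s(x)$. If $p$ divides $N/p$, then every
$x'$ has order $N$ and we are done. Otherwise one solution $x'$ has
order $N/p$ and the others have order $N$, so
$C_s(x')\equiv p^{1-s}C_s(x)$ modulo $V_N$. Repeating this $f$ times,
where $p^f\equiv1\pmod{N/p}$, gives $(1-p^{(1-s)f})C_s(x)\in V_N$.
\end{proof}

For $|y|=1$, $y\ne1$, put $f_m(y)=\Li_m(y)-(-1)^m\Li_m(1/y)$. Then
$$y\frac d{dy}f_m=f_{m-1},\qquad f_0(y)=\frac{1+y}{1-y},$$
and $f_s(e(x))$ is $2\sqrt{-1}\,C_s(x)$ or $2C_s(x)$ according as $s$ is
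even or odd. For $j\ge1$ let $R_j(y)=f_0(y^j)$. If $|w|=1$ and
$w^j\ne1$, define germs at $y=w$ by
$$\ell_w(y)=\log(y/w),\qquad
\Psi_{j,w}(y)=\int_w^yR_j\,\ell_w^{s-1}\,\frac{dy}y,$$
and put
$$v_j(w)=(-1)^{s-1}(s-1)!\,j^{-s}f_s(w^j).$$
The $v_j(w)$ are the numbers we wish to study. They are the constants of
integration that make the $\Psi_{j,w}$ fit together as $w$ varies.

\begin{lemma}\label{fit}
Let $\D$ be a closed disc of radius at most $\frac12$, centered on the
unit circle and containing no $j$-th root of unity. Let $u$ be a branch
of $\log y$ on $\D$. There is a polynomial $\beta_j(y,\xi)$ of degree
less than $s$ in $\xi$, with coefficients holomorphic on $\D$, such that
$$\beta_j(y,u(w))=\Psi_{j,w}(y)+v_j(w)\qquad
\text{for all } w\in\D \text{ with } |w|=1.$$
\end{lemma}

\begin{proof}
The functions $f_m(y^j)$ are iterated primitives of $R_j$, so they extend
holomorphically to $\D$. Take
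$$\beta_j(y,\xi)=(-1)^{s-1}(s-1)!\,j^{-s}
\sum_{i=0}^{s-1}\frac{j^i(\xi-u)^i}{i!}\,f_{s-i}(y^j).$$
On applying $y\,d/dy$ the sum telescopes, leaving $R_j\cdot(u-\xi)^{s-1}$.
Also $\beta_j(w,u(w))=v_j(w)$.
\end{proof}

We always expand germs at $w$ in the coordinate $h$ given by $y=w(1+h)$.
The treatment of denominators below is familiar from the theory of
$G$-functions (see \cite{andre}).

\begin{lemma}\label{taylor}
There is a constant $C$, depending only on $s$, with the following
property. Let $Y\ge2$ and let $w$ be a root of unity of order $N\le Y$.
Let $F$ be a product of at most $Y$ factors, each equal to $\ell_w$ or to
some $\Psi_{j,w}$ with $j\le Y$ and $w^j\ne1$. For each $T\ge1$ there is
a positive integer $\Delta\le Y^{CT}$, depending only on $s,N,Y,T$, such
that for $0\le l\le YT$ and $i<T$ the coefficient of $h^i$ in
$\Delta y^lF$ lies in $\Z[w]$ and has modulus $O(Y^{CT})$. Here the
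implied constant may depend on $F$, but not on $T,l,i$. An automorphism
$\sigma$ of $\overline\Q$ carries the expansions at $w$ to the
corresponding expansions at $\sigma w$.
\end{lemma}

\begin{proof}
Put $h=Nh'$. Since $1-w^j$ divides $N$ in $\Z[w]$, both $dy/y$ and
$R_j\,dy/y$ lie in $\Z[w][[h']]\,dh'$. Let $\delta_i$ be the least common
multiple of $1,\dots,i$. The coefficient of $h'^i$ in $\ell_w$ or
$\Psi_{j,w}$ then becomes integral on multiplication by $\delta_i^s$. In
a product, if the factors contribute exponents $i_1\ge i_2\ge\cdots$ of
sum less than $T$, then $i_k\le T/k$. So we may take
$$\Delta=N^T\prod_{k\le Y}\delta_{\lfloor T/k\rfloor}^s .$$
Chebyshev's bound $\log\delta_i=O(i)$ gives $\log\Delta=O(T\log Y)$.

Every $j$-th root of unity is at distance at least $4/(Nj)$ from $w$.
Hence $F$ is holomorphic for $|h|\le Y^{-2}$, and $|y^l|\le e^T$ there.
Cauchy's estimate gives the bound on the modulus. The last assertion is
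clear from the definitions.
\end{proof}

\section{Shidlovsky's lemma and a determinant inequality}

Let $\theta=z\,d/dz$. Let $\F=\C(z)^m$ be equipped with an additive map
$\partial$ satisfying $\partial(fP)=(\theta f)P+f\partial P$. A {\em
submodule} is a $\C(z)$-subspace stable under $\partial$. Let $\F_L$ be
the space of vectors of polynomials of degree at most $L$. We give it the
Hermitian norm for which the monomial vectors are orthonormal.

A {\em test} consists of a root of unity $w$, an integer $t\ge1$, and a
$\C(z)$-linear map $\lambda$ from $\F$ to the meromorphic germs at $y=w$,
on which $z$ acts as $y^t$. We require that
$\lambda(\partial P)=\theta\lambda(P)$, and that $\lambda(P)$ be
holomorphic for $P\in\C[z]^m$. We call $w^t$ the {\em base point} of the
test, and write $\lambda^{(i)}(P)$ for the coefficient of $h^i$ in
$\lambda(P)$.

Fix a finite family $\Lambda$ of tests, a subfamily $\Lambda^*$ of {\em
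distinguished} tests, and a positive integer $\mu$. Put
\begin{align*}
\K(L,T)&=\{P\in\F_L:\lambda^{(i)}(P)=0
 \text{ for } i<T,\ \lambda\in\Lambda\},\\
\K'(L,T)&=\{P\in\F_L:\lambda^{(i)}(P)=0
 \text{ for } i<T,\ \lambda\in\Lambda\setminus\Lambda^*\}.
\end{align*}
In this section $T$ tends to infinity while all other data stay fixed.
We make three hypotheses. The first is algebraic.

\begin{enumerate}
\item[(H1)] Every submodule of codimension at most $|\Lambda|/\mu$
contains, for each $\lambda\in\Lambda^*$, a vector $P_\lambda\in\C[z]^m$
with $\lambda^{(0)}(P_\lambda)\ne0$ that is annihilated by every other
test having the same base point.
\end{enumerate}

\begin{lemma}\label{shidlovsky}
Under {\rm(H1)} there are arbitrarily large $T$, and $L=\mu T+O(1)$, with
$$\dim\K'(L,T)\ge\dim\K(L,T)+|\Lambda^*|\,T.$$
\end{lemma}

\begin{proof}
Choose a nonzero polynomial $q$ and an integer $b\ge0$ such that
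$q\partial$ maps $\F_L$ into $\F_{L+b}$ for all $L$. Given a large $T_0$,
put $\K_i=\K(\mu T_0+bi,T_0-i)$ and let $W_i$ be its span over $\C(z)$.
Both $\K_i$ and $q\partial\K_i$ lie in $\K_{i+1}$. For some $i\le m$ we
have $W_i=W_{i+1}$, and then $W=W_i$ is a submodule. Put $L=\mu T_0+bi$
and $T=T_0-i$.

Some $\dim W_0$ of the coordinates determine a vector of $W_0$, so
$$(\mu T_0+1)\dim W_0\ge\dim\K_0\ge m(\mu T_0+1)-|\Lambda|T_0 .$$
Thus $W$ has codimension at most $|\Lambda|/\mu$, and (H1) applies to it.

Define a vector bundle $\E$ on $\P^1$ with generic fiber $W$ as follows.
Its local sections are the $P\in W$ that are regular at finite points,
have a pole of order at most $L$ at infinity, and make $\lambda(P)$
vanish to order $T$ for each test $\lambda$ based in the open set
considered. Define $\E'\supset\E$ in the same way, omitting the
distinguished tests. Then $H^0(\E)=\K(L,T)$ and
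$H^0(\E')\subset\K'(L,T)$.

Global sections generate $\E$ at the generic point. So $\E$ is a sum of
line bundles of non-negative degree, and $H^1(\E)=0$. Therefore
$\dim H^0(\E')-\dim H^0(\E)$ is the length of $\E'/\E$. At a point
$z_0$, consider the germs $(z-z_0)^kP_\lambda$, for $k<T$ and
$\lambda\in\Lambda^*$ based at $z_0$. By (H1) they lie in $\E'$ and are
linearly independent modulo $\E$. So the length is at least
$|\Lambda^*|T$.
\end{proof}

The other two hypotheses are arithmetic and analytic. They are to hold
for large $T$ and $L=\mu T+O(1)$, with constants $\tau,g\ge0$.

\begin{enumerate}
\item[(H2)] For $P\in\Z[z]^m$ the numbers $\lambda^{(i)}(P)$ are
algebraic, and $\Gal(\overline\Q/\Q)$ permutes $\Lambda$ so that
$\sigma(\lambda^{(i)}(P))=(\sigma\lambda)^{(i)}(P)$. There are positive
integers $\Delta_\lambda=\Delta_{\sigma\lambda}\le e^{\tau T}$ such that
$\Delta_\lambda\lambda^{(i)}(P)$ is an algebraic integer of modulus at
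most $e^{\tau T+o(T)}$, for $i<T$ and every monomial vector $P\in\F_L$.

\item[(H3)] The points $w$ of the distinguished tests lie within $\rho/4$
of the center of a closed disc $\D$ of radius $\rho\le\frac12$. The
family $\Lambda^*$ is divided into $B$ groups of $M$ tests each. For each
group there are linear maps $G_0,\dots,G_{\kappa-1}$ from $\C[z]^m$ to
the holomorphic functions on $\D$, with
$\sup_\D|G_\nu(P)|\le e^{gT+o(T)}\|P\|$ on $\F_L$. For each $\lambda$ in
the group there is a constant $\xi_\lambda$, independent of $T$, such that
$$\lambda(P)\equiv\sum_{\nu<\kappa}\xi_\lambda^\nu\,G_\nu(P)
\pmod{(y-w)^T}\qquad\text{for } P\in\K'(L,T).$$
\end{enumerate}

\begin{proposition}\label{det}
Assume {\rm(H1)--(H3)} and $g\le M/8\kappa$. Then
$$BM^2\le10\,\kappa\,|\Lambda|\,\bigl(\tau+\log(4/\rho)\bigr).$$
\end{proposition}

\begin{proof}
Take $L,T$ from Lemma \ref{shidlovsky} and put $\tau'=\tau+\log(4/\rho)$.
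Let $E$ be the matrix of the linear forms $\Delta_\lambda\lambda^{(i)}$
on $\F_L$, for $\lambda\in\Lambda$ and $i<T$. Its kernel is $\K(L,T)$
and its rank $r$ is at most $|\Lambda|T$. Some $r\times r$ minor is a
nonzero algebraic integer, so it has a conjugate of modulus at least $1$.
The Galois group permutes the rows of $E$, so this conjugate is another
minor up to sign. Hence the product of the nonzero singular values of $E$
is at least $1$. Each of them is at most $e^{\tau'T+o(T)}$.

Put $T_1=\lfloor MT/2\kappa\rfloor$. Let $\mathcal H\subset\K'(L,T)$ be
the subspace on which the $G_\nu(P)$ of all the groups vanish to order
$T_1$ at the center of $\D$. This imposes at most $BMT/2$ conditions, so
Lemma \ref{shidlovsky} gives
$$\dim\mathcal H\ge\dim\ker E+BMT/2 .$$
Let $P\in\mathcal H$ have norm $1$. By Schwarz's lemma,
$|G_\nu(P)|\le2^{-T_1}e^{gT+o(T)}$ on the concentric disc of radius
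$\rho/2$. Apply Cauchy's estimate on the circle $|y-w|=\rho/4$. For
distinguished $\lambda$ and $i<T$ it gives
$$|\Delta_\lambda\lambda^{(i)}(P)|\le2^{-T_1}e^{(\tau'+g)T+o(T)}
\le e^{(\tau'-M/5\kappa)T+o(T)},$$
since $\frac12\log2-\frac18>\frac15$. The other entries of $EP$ are zero.
By the minimax principle, at least $BMT/2$ of the nonzero singular values
are at most $e^{(\tau'-M/5\kappa)T+o(T)}$. Multiplying all the nonzero
singular values, we obtain
$$0\le|\Lambda|\tau'T^2-\frac{BMT}2\cdot\frac{MT}{5\kappa}+o(T^2).$$
Now let $T$ tend to infinity.
\end{proof}

\section{Proof and generalization of Theorem A}

We prove a statement in every weight, which also shows that the
independent values can be found among the first few.

\begin{theorem}\label{rank}
Let $s\ge2$, $X\ge3$, $1\le H\le X$ and $d\ge1$. The number of integers
$N\in(X,2X]$ for which the $C_s(a/N)$, $1\le a\le H$, span a $\Q$-space
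of dimension at most $d$ is
$$O\bigl(X(\log X)^3(d^2/H)^{2/3}\bigr).$$
\end{theorem}

Take $s=2$ and $H=X$. By Lemma \ref{primitive}, the number of
$N\in(X,2X]$ with $\rk(N)\le d$ is $O(X^{1/3}d^{4/3}(\log X)^3)$. Summing
over dyadic intervals gives the second assertion of Theorem A. For
$d=\sqrt{2X}/(\log X)^3$ the bound is $O(X/\log X)$, which gives the
first.

\begin{proof}[Proof of Theorem \ref{rank}]
We may assume that $d$ is an integer. Seventy intervals of the form
$(X',1.01X']$, with $X\le X'<2X$, cover $(X,2X]$. So it suffices to bound
the set $S$ of those $N$ in the theorem that lie in one such interval. We
assume that $S$ is not empty.

\smallskip\noindent{\em Parameters.}
Let $C_1\ge1$ be a constant depending only on $s$, to be fixed below. Put
$$A=\Bigl(\frac H{4C_1d^2}\Bigr)^{1/3},\qquad n=\lceil C_1A^2d^2\rceil .$$
The claim is that $|S|=O(X(\log X)^3/A^2)$. This is trivial if
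$A=O(\log X)$, so we may assume that $A$ exceeds a large constant times
$\log X$. Then $2nA\le H$.

Let $\A$ be the set of primes in $(A,1.01A]$, and let $p=|\A|$. By the
prime number theorem $p\asymp A/\log A$. An integer $N\le2X$ has at most
$\log(2X)/\log A$ prime factors greater than $A$, so it is divisible by
at most a quarter of the primes in $\A$. In the same way it is divisible
by at most a quarter of the primes in $(Ad,2Ad]$. Hence at least half of
the primes in $(Ad,2Ad]$ divide at most half of the elements of $S$. Let
$\T$ be the set of primes with this property, and let $B=|\T|$. Then
$$Ad/\log X\ll B\ll pd .$$

For each $t\in\T$ there are at least $3p|S|/8$ pairs $(a,N)\in\A\times S$
with $a\nmid N$ and $t\nmid N$. Choose $M=\lceil p|S|/4\rceil$ of them.
The corresponding points $e(a/N)$ are distinct, and we call them the
{\em points chosen for $t$}.

Put $\rho=A/X'$, and let $\D$ be the closed disc of radius $\rho$ about
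$e(\rho)$. Since $|a/N-\rho|\le0.01\rho$, every chosen point is within
$\rho/4$ of the center. Since $\rho\le1/2n$, the disc contains no root of
unity of order at most $n$.

\smallskip\noindent{\em The module.}
For $t\in\T$ let $y_t$ be a $t$-th root of $z$. Let $\QQ_t$ be the space
of polynomials of degree less than $s$ in a variable $\ell$ over
$\C(y_t)$. It has the basis $y_t^k\ell^i$ ($0\le k<t$, $0\le i<s$) over
$\C(z)$. Put
$$\QQ=\bigoplus_{t\in\T}\QQ_t,\qquad \F=\C(z)^n\oplus\QQ .$$
For $P=(P_1,\dots,P_n;(Q_t)_t)$, define $\partial P$ to have components
$\theta P_j$ and
$$\frac1t\Bigl(y_t\frac{\partial Q_t}{\partial y_t}
+\frac{\partial Q_t}{\partial\ell}
+\ell^{s-1}\sum_{j=1}^nP_j(z)R_j(y_t)\Bigr).$$

\smallskip\noindent{\em The tests.}
These are of two kinds. Let $N\in S$ and $a\in\A$ with $a\nmid N$. Since
$na\le H$, the values $C_s(ja/N)$, $j\le n$, span a $\Q$-space of
dimension at most $d$. So there are $d$ vectors $r\in\Z^n$ whose complex
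span contains $(v_j(e(a/N)))_{j\le n}$. For each such $r$ and {\em every}
primitive $N$-th root of unity we take the test
\begin{equation}\label{first}
P\longmapsto\sum_{j=1}^nr_jP_j(z)
\end{equation}
based at that root, with $y=z$.

Next, for $t\in\T$, for $N\in S$ prime to $t$, and for every primitive
$N$-th root of unity $w$, we take the test
\begin{equation}\label{second}
\lambda_{t,w}(P)=Q_t(y,\ell_w(y))+\sum_{j=1}^nP_j(y^t)\,\Psi_{j,w}(y).
\end{equation}
It is defined because $N>n$, and $\partial$ was chosen so that
$\lambda_{t,w}\partial=\theta\lambda_{t,w}$. We distinguish
$\lambda_{t,w}$ when $w$ is a point chosen for $t$. This gives $B$ groups
of $M$ tests.

The total number of tests satisfies
$$|\Lambda|\le2X|S|(pd+B)\le C_0X|S|pd,$$
where $C_0\ge1$ is absolute. Put $\mu=\lceil2C_0X|S|pd/n\rceil$. Then
$|\Lambda|/\mu\le n/2$. As $n\le X$, we also have
$\mu\le4C_0X|S|pd/n$.

\smallskip\noindent{\em Hypothesis} (H1).
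Let $W$ be a submodule of codimension at most $n/2$, and fix $t\in\T$. We
claim that $W$ contains the basis vector $y_t\in\QQ_t$.

The image of $W$ in $\F/\QQ=\C(z)^n$ is stable under $\theta$, so its
reduced echelon basis consists of constant vectors. Its dimension is at
least $n/2$, which exceeds $n/t$. Hence there is a $P\in W$ whose image is
a constant vector $(c_j)$ with $c_j\ne0$ for some $j$ prime to $t$. Let
$j_0$ be the least such $j$. Note that $\partial P\in W\cap\QQ$.

The module $\QQ$ is the direct sum of the submodules
$\QQ_{t',k}=\bigoplus_{i<s}\C(z)\,y_{t'}^k\ell^i$. All composition
factors of $\QQ_{t',k}$ are isomorphic to $\C(z)z^{k/t'}$. Since $\T$
consists of primes, the factor $\C(z)z^{1/t}$ occurs only in $\QQ_{t,1}$.
It follows that $W\cap\QQ$ contains the $\QQ_{t,1}$-component of each of
its elements.

Write $y$ for $y_t$. In the $\QQ_{t,1}$-component of $t\,\partial P$, the
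coefficient of $\ell^{s-1}$ has the form $y\,dF/dy+\phi$. Here $F$ is a
rational function, and
$$\phi(y)=2\sum_{\substack{k\ge1\\k\equiv1\ (t)}}
\Bigl(\sum_{j\mid k,\ j\le n}c_j\Bigr)y^k$$
is the part of $\sum c_jR_j(y)$ that lies in $y\,\C(y^t)$. By Dirichlet's
theorem there is a prime $q>n$ with $j_0q\equiv1\pmod t$. The coefficient
of $y^{j_0q}$ in $\phi$ is $2c_{j_0}$. So the coefficients of $\phi$ are
periodic and not all zero, and $\phi$ has a simple pole on the unit
circle. But $y\,dF/dy$ has no simple pole there. Thus
$W\cap\QQ_{t,1}\ne0$.

Take a nonzero element of $W\cap\QQ_{t,1}$ of least degree $i$ in $\ell$,
and scale it to the form $y(\ell^i+b\ell^{i-1}+\cdots)$ with $b\in\C(z)$.
Applying $t\partial-1$ gives $y((i+t\theta b)\ell^{i-1}+\cdots)$. If
$i>0$ this is not zero, because $1/z$ has no rational primitive. So $i=0$,
which proves the claim.

We have $\lambda_{t,w}^{(0)}(y_t)=w\ne0$. The vector $y_t$ is annihilated
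by the tests \eqref{first} and by all $\lambda_{t',w'}$ with $t'\ne t$.
No other $\lambda_{t,w'}$ has base point $w^t$, since the $t$-th power
map is injective on roots of unity of order prime to $t$. This proves
(H1).

\smallskip\noindent{\em Hypothesis} (H2).
The Galois group permutes the tests \eqref{first}, because the vectors
$r$ are integral. It also permutes the tests \eqref{second}. On $\F_L$
only powers $y^l$ with $l\le2Ad(L+1)$ occur, and $Ad\mu\le X^{O(1)}$. So
Lemma \ref{taylor}, with $Y=X^{O(1)}$, gives (H2) with $\tau=O(\log X)$.

\smallskip\noindent{\em Hypothesis} (H3).
Let $u$ and $\beta_j$ be as in Lemma \ref{fit}. For the group belonging
to $t$, define the $G_\nu$ by
$$Q_t(y,u-\xi)+\sum_{j=1}^nP_j(y^t)\,\beta_j(y,\xi)
=\sum_{\nu<s}\xi^\nu\,G_\nu(P).$$
Let $w=e(a/N)$ be a point chosen for $t$, and let $P\in\K'(L,T)$. Then
$w^t$ is a primitive $N$-th root of unity. The tests \eqref{first} based
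there give
$$\sum_{j=1}^nP_j(y^t)\,v_j(w)\equiv0\pmod{(y-w)^T}.$$
By Lemma \ref{fit}, the congruence in (H3) holds with $\xi_\lambda=u(w)$
and $\kappa=s$. On $\D$ we have $|y|\le e^\rho$, so we may take
$$g=2Ad\mu\rho\le\frac{8C_0A^2d^2\,p|S|}n\le\frac{32C_0}{C_1}\,M .$$
With $C_1=256sC_0$ this is at most $M/8s$.

\smallskip
Proposition \ref{det} now applies. Since $1/\rho\le2X$, it gives
$$Bp^2|S|^2\ll X|S|pd\log X .$$
Using $B\gg Ad/\log X$ and $p\gg A/\log X$, we conclude that
$|S|\ll X(\log X)^3/A^2$.
\end{proof}

\begin{remark}
The heights of the supposed linear relations enter only through the
vectors $r$ in \eqref{first}, and are absorbed in the terms $o(T)$. The
relations may be quite different for different $N$. Their rationality is
what allows the tests \eqref{first} to be imposed once for all $t\in\T$.
\end{remark}

\section{Proof and generalization of Theorem B}

\begin{theorem}\label{generic}
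Fix $s\ge2$, $d\ge1$ and $\epsilon>0$. There is a $c>0$ such that the
following holds for all but $O(X^\epsilon)$ of the integers $N\le X$. For
every $\Q(\zeta_N)$-subspace $V\subset\C$ of dimension at most $d$, at
most $N^{-c}\varphi(N)$ units $a$ modulo $N$ satisfy $C_s(a/N)\in V$.
\end{theorem}

To deduce Theorem B, take $s=2$ and $d=r+1$, and choose $a_1,\dots,a_r$
in turn. At each step let $V$ be spanned by $1$, $\pi^2$ and the values
already chosen. The next value lies in $V$ with probability at most
$N^{-c}$.

\begin{proof}
Put $\gamma=\min(\epsilon,1)/(2d+2)$, and fix an integer $n>d+1+1/\gamma$.
We will take $c$ small in terms of these. Implied constants may depend on
$s,d,n$, and $X$ is assumed large. It suffices to bound the set $S$ of
exceptional $N\in(X,2X]$, which we assume is not empty. Put
$\eta=(2X)^{-c}$. For $N\in S$ there are a space $V$ of dimension at most
$d$ and a set $\Omega_N$ of at least $\eta\varphi(N)$ units such that
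$C_s(a/N)\in V$ for $a\in\Omega_N$.

\smallskip\noindent{\em Choice of points.}
Let $\Pi$ be the set of the first $U=\lceil8(n+\log X)/\eta\rceil$ primes.
They are at most $U^2$, and $U=X^{O(c)}$. At least half of them are prime
to any given $N\in S$. So there are at least $U\eta\varphi(N)/2$ pairs
$(a,j)$, with $a$ a unit and $j\in\Pi$, such that $ja\in\Omega_N$. The
units $a$ occurring in fewer than $n$ pairs account for at most
$n\varphi(N)\le U\eta\varphi(N)/8$ of them. Hence at least
$\eta\varphi(N)/4$ units occur in $n$ or more pairs.

Put $\rho=\eta\,U^{-3}(\log X)^{-2}$. Discard $a$ if $e(a/N)$ is within
$2\rho$ of a $j$-th root of unity for some $j\in\Pi$. This removes at most
$U^3(\rho N+1)\le\eta\varphi(N)/8$ units. Now apply the pigeonhole
principle to the $n$-element subsets of $\Pi$ and to a cover of the circle
by $O(1/\rho)$ arcs of length $\rho/4$. We obtain one set $J\subset\Pi$
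with $|J|=n$, and
\begin{equation}\label{many}
M\ge|S|\,X^{1-O(c)}
\end{equation}
points $w=e(a/N)$ in one arc, each with $N\in S$ and $Ja\subset\Omega_N$.
Let $\D$ be the closed disc of radius $\rho$ about one of these points. It
contains no $j$-th root of unity with $j\in J$.

\smallskip\noindent{\em The module and the tests.}
Put $k=\lceil X^\gamma\rceil$, and take $y=z$ in all tests. On the
polynomial ring $\C(z)[\ell,(\Psi_j)_{j\in J}]$ extend $\theta$ to a
derivation $\partial$ by
$$\partial\ell=1,\qquad\partial\Psi_j=R_j\,\ell^{s-1}.$$
Let $\F$ have as basis the monomials $\ell^i\Psi^I$ with
$i+(s-1)|I|\le(s-1)k$. It is stable under $\partial$, and its dimension
$m$ is at least $k^n/n!$.

For each of the $M$ points $w$, of order $N$ say, we can write
$$v_j(w)=\sum_{i=1}^dr_{ij}\,\omega_i\quad(j\in J),\qquad
r_{ij}\in\Z[\zeta_N],\quad\omega_i\in\C .$$
For $\sigma\in\Gal(\Q(\zeta_N)/\Q)$ and $P\in\F$, expand
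$$P\Bigl(z,\ \ell_{\sigma w},\
\bigl(\Psi_{j,\sigma w}+\textstyle\sum_i\sigma(r_{ij})\,b_i\bigr)_{j\in J}\Bigr)$$
as a polynomial in indeterminates $b_1,\dots,b_d$. It has degree at most
$k$, and each of its coefficients is a test based at $\sigma w$. The
constant coefficient depends only on the point $\sigma w$, and we include
it just once for each point. The distinguished tests are the constant
coefficients at the $M$ chosen points. They form a single group, so $B=1$.
We have $|\Lambda|\le2XM(k+1)^d$, and we put
$\mu=\lceil2|\Lambda|/m\rceil$.

\smallskip\noindent{\em The hypotheses.}
For (H1) it suffices to show that every nonzero submodule contains $1$.
Indeed, the constant coefficients send $1$ to $1$, and the other tests
annihilate it.

Order the monomials by $|I|$, then lexicographically by $I$, then by $i$.
The derivation $\partial$ sends each monomial to a combination of smaller
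ones. In a nonzero submodule take a nonzero $P$ with least leading
monomial and with leading coefficient $1$. Then $\partial P=0$, and we
must show that this forces $P\in\C$. If $P\in\C(z)[\ell]$, this follows
from the transcendence of $\log z$. Otherwise we apply the operators
$\partial/\partial\Psi_j$, which commute with $\partial$, until $P$ has
the form $Q(z,\ell)+\sum c_j\Psi_j$ with the $c_j\in\C(z)[\ell]$ not all
zero. Each $c_j$ is killed by $\partial$, so it is constant. Then
$$\theta\bigl(Q(z,\log z)\bigr)=-(\log z)^{s-1}\sum_{j\in J}c_jR_j(z).$$
If $c_j\ne0$, the right side has a simple pole at a primitive $j$-th root
of unity, and the left side cannot have one. This proves (H1).

Lemma \ref{taylor}, with $Y=X^{O(1)}$, gives (H2) with $\tau=O(\log X)$.

For (H3), let $G_\nu(P)$ be the coefficient of $\xi^\nu$ in
$P(z,u-\xi,(\beta_j(z,\xi))_j)$. This polynomial has degree at most
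$(s-1)k$ in $\xi$, so we may take $\kappa=sk$. Let $P\in\K'(L,T)$ and let
$w$ be a chosen point. Take $\sigma=1$ and $b_i=\omega_i$ in the expansion
above. All its nonconstant coefficients vanish to order $T$, so Lemma
\ref{fit} gives the required congruence with $\xi_\lambda=u(w)$. We may
take
$$g=\mu\rho\le\frac{|\Lambda|}m+\frac12\ll XMk^{d-n}+1 .$$
Since $\gamma(n-d-1)>1$, and since $M/k$ is large by \eqref{many}, this is
at most $M/8sk$.

\smallskip
Proposition \ref{det} gives $M\ll Xk^{d+1}\log X$. With \eqref{many} we
obtain $|S|\le X^{\gamma(d+1)+O(c)}$. This is at most $X^\epsilon$ when
$c$ is small enough.
\end{proof}

\section{Bloch groups and the regulator map}

Let $F\subset\C$ be a number field with Bloch group $\B(F)$. The function
$D_2$ induces the volume map $\B(F)\otimes\Q\to\R$, which is the imaginary
part of the regulator. When $F$ is stable under complex conjugation,
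Neumann and Yang \cite{neumann-yang} compute an upper bound for the rank
of this map, and observe that Ramakrishnan's conjecture makes the bound
exact. For $F=\Q(\zeta_N)$ their bound is $\varphi(N)/2$, the full rank of
$\B(F)$. The symbols $[\zeta_N^a]$ lie in $\B(F)\otimes\Q$, because
$\zeta\wedge(1-\zeta)$ is torsion for a root of unity $\zeta$. So Theorem
A supplies an unconditional bound in the other direction.

\begin{corollary}
For almost all $N$, the volume map on $\B(F)\otimes\Q$ has rank at least
$\sqrt N/(\log N)^3$ for every number field $F\subset\C$ containing
$\zeta_N$.\qed
\end{corollary}

In the same way, Theorem B says that for fixed $r$ and almost all $N$ the
regulator is injective on the span of almost every $r$-tuple of the
symbols $[\zeta_N^a]$.

\begin{remark}
By Beilinson \cite{beilinson}, the numbers $C_s(a/N)$ are, up to a common
normalization, regulators of the cyclotomic elements of
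$K_{2s-1}(\Q(\zeta_N))\otimes\Q$. Theorems \ref{rank} and \ref{generic}
therefore give the same conclusions for all these higher $K$-groups.
\end{remark}

Cyclotomic fields have complex multiplication, so the real part of the
regulator vanishes on their Bloch groups \cite{neumann-yang}. The results
above thus concern volumes only, and they leave open the conjecture of
Neumann and Yang on the irrationality of Chern-Simons invariants. It also
remains open whether $\rk(N)$ tends to infinity along the whole sequence
of integers.

\end{document}
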